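\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\tO}{\tilde{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\floor}[1]{\lfloor #1\rfloor}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{The 7/5 Exponent for Weighted $+4$ Spanners Is Tight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every weighted graph on $n$ vertices has a subgraph with $\tO(n^{7/5})$ edges that preserves all distances up to an additive $+4W$, where $W$ is the maximal edge weight on the relevant shortest path. The exponent $7/5$ goes back to Chechik's $+4$ spanner for unweighted graphs from 2013. The optimal exponent is known to be $3/2$ for stretch $+2W$, and $4/3$ for every constant stretch from $+6W$ on. For $+4W$ it was only known to lie between $4/3$ and $7/5$.

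In this work we show that it is $7/5$. We construct weighted graphs in which every $+4W$ spanner has $n^{7/5}/2^{O(\sqrt{\log n})}$ edges. The bound holds even if the stretch is measured by the heaviest edge of the whole graph, and even if all the weights lie in $[1,1+\varepsilon]$, for an arbitrarily small $\varepsilon>0$.

It follows that $+4W$ spanners must be polynomially denser than $+6W$ spanners and than $+4W$ emulators, both of which exist with $\tO(n^{4/3})$ edges. It also follows that no polynomial improvement of Chechik's bound for unweighted graphs can extend to weighted ones.
\end{abstract}

\section{Introduction}

Let $G=(V,E,w)$ be an undirected graph with $n$ vertices and positive edge weights, and let $d_G$ be its shortest path metric. A subgraph $H$ of $G$ is a {\em $+\beta$ spanner} if all $u,v\in V$ satisfy
\[
d_H(u,v)\le d_G(u,v)+\beta .
\]
An {\em emulator} may also use edges that are not in $G$, provided that it shortens no distance. The {\em size} of $H$ is its number of edges.

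Spanners go back to \cite{PS89}. For multiplicative stretch, the greedy algorithm of \cite{ADD93} has optimal size under Erd\H{o}s' girth conjecture. For constant additive stretch in unweighted graphs there are three classical bounds: size $O(n^{3/2})$ for $+2$ \cite{ACIM99,EP04}, size $\tO(n^{7/5})$ for $+4$ \cite{Che13}, and size $O(n^{4/3})$ for $+6$ \cite{BKMP10}.\footnote{We write $\tO(\cdot)$ for bounds that hold up to polylogarithmic factors. Logarithms are in base 2.} The first is tight because of graphs of girth 6. Abboud and Bodwin \cite{AB17} proved that no constant stretch allows an exponent below $4/3$. This leaves the stretch $+4$. Whether its exponent can be lowered to $4/3$, or lowered at all, is regarded as the main open problem on spanners of constant additive stretch \cite{Survey20,LL24}. Recent work has improved the bounds for $+4$ spanners that serve a restricted set of pairs \cite{CCTY26}, but not the all-pairs bound.

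In a weighted graph the stretch has to scale with the weights. A $+cW_{\max}$ spanner has additive stretch $c$ times the largest weight in $G$. A $+cW$ spanner has stretch $c\cdot W_{u,v}$ for each pair $u,v$, where $W_{u,v}$ is the largest weight on the shortest $u-v$ path. The second guarantee implies the first. All three classical bounds have been carried over to this setting, up to logarithmic factors. Ahmed et al.\ \cite{ABSKS20} obtained $+2W_{\max}$ and $+4W_{\max}$ spanners. Elkin, Gitlitz and Neiman \cite{EGN21} gave a fast construction of $+2W$ spanners of size $\tO(n^{3/2})$, a $+(6+\varepsilon)W$ spanner of size $O(n^{4/3}/\varepsilon)$, and a $+4W$ emulator of size $\tO(n^{4/3})$. La and Le \cite{LL24} then reached stretch $+6W$ with size $\tO(n^{4/3})$. For stretch $+4W$ the best size is $\tO(n^{7/5})$ \cite{ABSKS20,EGN21,ABHKS21}. To our knowledge, the best lower bound in the literature for this stretch is $\Omega(n^{4/3})$, which is given by graphs of girth 8 \cite{Ben66}.

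\paragraph{Our results.}
We close this gap for weighted graphs. For every $\varepsilon>0$ and every large $n$, we construct an $n$-vertex graph with weights in $[1,1+\varepsilon]$ in which every $+4W_{\max}$ spanner, and hence every $+4W$ spanner, has size at least
\[
n^{7/5}\big/\,2^{O(\sqrt{\log n})}
\]
(Theorem~\ref{thm:main}). The hidden constant does not depend on $\varepsilon$.

Together with the results above, this determines the worst-case size of $+cW$ spanners and of $+cW_{\max}$ spanners for every even constant $c\ge 2$. Up to $n^{o(1)}$ factors, it is $n^{3/2}$ for $c=2$, it is $n^{7/5}$ for $c=4$, and it is $n^{4/3}$ for $c\ge6$. Comparing with the emulator of \cite{EGN21}, we also see that at stretch $+4W$ the subgraph requirement costs a factor of $n^{1/15-o(1)}$.

Our graphs use small differences between the weights in an essential way. The theorem does not determine the exponent for graphs with unit weights, nor for stretch $+cW$ with a constant $4<c<6$. It does show that an algorithm beating Chechik's exponent would have to fail under arbitrarily small perturbations of the weights, unlike the three classical constructions.

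\paragraph{Overview of our construction and analysis.}
The spanner of \cite{Che13} connects $\tO(n^{3/5})$ sampled vertices in pairs, by paths that have up to $n^{1/5}$ new edges each. A route through these paths may lose $2W$ at each of its two ends, so it cannot afford any loss in between. We build a graph in which this is unavoidable. All counts in this overview are up to $n^{o(1)}$ factors, and $Q=n^{1/10}$.

We first build a graph with $Q^6$ {\em terminals}, and $Q^{12}$ unique shortest paths between them, each having $Q^2$ edges of its own. The paths are robust at their ends: changing the first or the last edge costs more than $4W$. We then replace each terminal by $Q^4$ copies. A sparse subgraph misses the first edge, the last edge and a private edge of some path between two copies. The first two omissions cost $2W$ each, and the third costs a positive amount. Accumulating detours in several places is also the principle behind the lower bounds of \cite{Woo06,AB17}.

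Many unique shortest paths can be obtained from point-line incidences, as was done by Coppersmith and Elkin \cite{CE06}. We use lines through two columns of integer points, sampled at the Farey fractions. This is a form of the classical grid example for the Szemer\'edi--Trotter theorem \cite{ST83}. Such lines are shortest only by a tiny margin, and the difficulty is to make the ends robust. Scaling the weights does not help, since it scales $W$ as well. A large margin must be made of long paths, and these cost vertices.

Our main idea is a second, coarse geometry that has large margins and is cheap. Each vertex has a {\em position} in $\Z^2$, in addition to a {\em height} that carries the lines. Each path has a {\em class}, which is a pair of numbers with $m$ digits in base $\lambda$, where $\lambda^m=Q$. At a {\em switch} of level $j$, a path may jump by $\lambda^j$ in one coordinate of its position. It does so if the first $j$ digits of the corresponding coordinate of its class exceed a threshold. The long jump magnifies a small difference between the class and the threshold into a large margin. Such a switch is expensive, but only $Q^2/\lambda^j$ of them are needed. A jump also lowers the height. Since there are two coordinates, these drops can be chosen to cancel the slopes of $Q^2$ different families of lines. All the families then fit into the same narrow range of heights.

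Layered graphs with one threshold per layer and unit jumps appear in the hopset lower bound of Bodwin and Hoppenworth \cite{BH23}. We order the thresholds by the van der Corput sequence, as in the digital segments of \cite{CPS12}.

Finally, a pair of terminals selects its path through the lengths of its connections to this graph. A convex function selects the class and the approximate position. A sum of squares of digits selects the exact position; this is Behrend's idea \cite{Beh46}, which is also used in \cite{AB17,Bod21}. The connections run through shared trees, which keep different terminals far apart without using too many vertices.

\subsection{Organization}
Section~\ref{sec:prel} fixes the parameters and recalls two elementary facts. The layered graph is built in Section~\ref{sec:core}, and the terminals are attached to it in Section~\ref{sec:term}. The lower bound is derived in Section~\ref{sec:lower}.

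\section{Preliminaries}\label{sec:prel}

For a positive integer $N$ let $[N]=\{0,\dots,N-1\}$. Paths are simple, while walks need not be. Floors and residues of vectors are taken in each coordinate. Fix an integer $m\ge4$, and set
\[
\lambda=2^m,\qquad Q=\lambda^m,\qquad A=\lambda^6,\qquad M=2Q^3 .
\]
We write $f\lesssim g$ if $f\le\lambda^{c_0}g$ for an absolute constant $c_0$. Thus $m$, $2^{O(m)}$ and $A$ are all $\lesssim1$.

Write $x\in[Q]$ in base $\lambda$ as $x=\sum_{j=1}^m x[j]\lambda^{m-j}$, and let $N_j(x)=\floor{x/\lambda^{m-j}}$ be the number formed by its first $j$ digits. For $x\in[Q]^2$, let $\phi(x)\in[\lambda]^{2m}$ list the digits of both coordinates. Let $\Theta\subseteq[Q]$ be the set of numbers that have no digit equal to $0$ or $\lambda-1$. Then $|\Theta|\ge(1-2m/\lambda)Q\ge Q/2$, and every $x\in\Theta$ satisfies $Q/\lambda\le x\le Q-Q/\lambda$.

Until Section~\ref{sec:lower}, each edge has a positive integer {\em length} and a nonnegative {\em energy}. The energy is zero unless stated otherwise, and its role is to break ties. We denote the total length and energy of a walk $Z$ by $\ell(Z)$ and $\En(Z)$.

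For an integer $h\ge0$, let $\rev_j(h)\in[\lambda^j]$ be the number obtained by reversing the $j$ lowest base-$\lambda$ digits of $h$. The next lemma is the usual discrepancy bound for the van der Corput sequence.

\begin{lemma}\label{lem:vdc}
Let $N\in[\lambda^j]$, and let $X\ge0$ be an integer. The number of integers $0\le h<X$ with $\rev_j(h)<N$ is within $j\lambda$ of $XN/\lambda^j$. It equals $XN/\lambda^j$ if $\lambda^j$ divides $X$.
\end{lemma}
\begin{proof}
The integers $0\le x<N$ can be partitioned into at most $j\lambda$ intervals of the form $[k\lambda^e,(k+1)\lambda^e)$ with $0\le e<j$. The integers $h$ for which $\rev_j(h)$ lies in such an interval form a residue class modulo $\lambda^{j-e}$. The number of them below $X$ is within 1 of $X\lambda^e/\lambda^j$, with no error if $\lambda^j$ divides $X$. Now sum over the intervals.
\end{proof}

The {\em Farey sequence} of order $Q$ lists, in increasing order, the reduced fractions in $[0,1]$ whose denominator is at most $Q$. The {\em mediant} of two consecutive terms $p/q<p'/q'$ is $(p+p')/(q+q')$, and it lies between them.

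\begin{lemma}[{\cite[Chapters III and XVIII]{HW08}}]\label{lem:farey}
The Farey sequence of order $Q$ has between $\Omega(Q^2)$ and $O(Q^2)$ terms. Consecutive terms $p/q<p'/q'$ satisfy $p'q-pq'=1$ and $q+q'>Q$. In particular, their mediant is within $1/(qQ)$ of $p/q$ and within $1/(q'Q)$ of $p'/q'$.
\end{lemma}

\section{A layered graph with many unique shortest paths}\label{sec:core}

\paragraph{Construction.}
We define an infinite layered graph $K$, of which only a finite part will be used. Consecutive layers are joined by {\em steps}. There are two kinds of steps, and each step has a {\em time} in $[0,1]$.
\begin{itemize}
\item For every two consecutive terms $f<f'$ of the Farey sequence of order $Q$, there is a {\em slide} from $f$ to $f'$. Its time is their mediant.
\item Let $I_j=\lambda^{2m-j}$. For every coordinate $c\in\{1,2\}$, level $j\in\{1,\dots,m\}$ and index $h\in[I_j]$, there is a {\em switch} $(c,j,h)$. Its time is $h/I_j$.
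\end{itemize}
Number the steps $1,\dots,L$ in order of time, breaking ties arbitrarily. Note that $L\lesssim Q^2$. Let $\tau_i$ be the time of step $i$, and let $\tau_0=0$. Let $f_i$ be the Farey fraction reached by the slides among the first $i$ steps, and let $q_i$ be its denominator. Thus $f_0=0$, $f_L=1$ and $q_0=q_L=1$. The time $\tau_i$ lies between the two mediants adjacent to $f_i$ (or between $f_i$ and its only adjacent mediant, if $f_i\in\{0,1\}$). Hence Lemma~\ref{lem:farey} gives
\begin{equation}\label{eq:time}
|f_i-\tau_i|\le\frac1{q_iQ}.
\end{equation}

For $0\le i\le L$, layer $i$ consists of the vertices $(i,y,z)$ with {\em position} $y\in\Z^2$ and {\em height} $z\in\frac1{q_i}\Z$. The edges of step $i$ join layer $i-1$ to layer $i$, as follows.

If step $i$ is a slide, we join $(i-1,y,z)$ to $(i,y,z')$ for all $y,z,z'$. This edge has length 1 and energy $(z'-z)^2/(f_i-f_{i-1})$.

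If step $i$ is the switch $(c,j,h)$, we join each vertex $(i-1,y,z)$ to two vertices:
\[
\begin{array}{lll}
(i,\;y,\;z) & \text{by a {\em stay edge} of length} & 2A\lambda^j,\\[2pt]
(i,\;y+\lambda^je_c,\;z-M\kappa_{c,j}) & \text{by a {\em jump edge} of length} & 2A\lambda^j+A(\rev_j(h)+1).
\end{array}
\]
Here $e_1,e_2$ are the standard unit vectors, $\kappa_{c,j}=\lambda^{c-1}(\lambda-1)$ for $j<m$, and $\kappa_{c,m}=\lambda^c$.

A {\em class} is a pair $\theta=(\theta_1,\theta_2)\in\Theta^2$. A {\em $\theta$-walk} goes from layer 0 to layer $L$ using one edge of each step, and takes a jump edge at the switch $(c,j,h)$ if and only if $\rev_j(h)<N_j(\theta_c)$. It may use any edge at a slide.

\paragraph{Analysis.}
All the $\theta$-walks jump at the same switches. Let $D(\theta)\in\Z^2$ be their total change in position. Let $U_i(\theta)$ be the sum of $\kappa_{c,j}$ over the jumps they make in the first $i$ steps, and let $u(\theta)=U_L(\theta)$. We first show that the jumps lower the height at an almost constant rate, and that this rate identifies the class.

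\begin{lemma}\label{lem:shift}
For every class $\theta$ the following hold.
\begin{enumerate}
\item Both coordinates of $D(\theta)$ are multiples of $Q$ in $[0,mQ^2]$.
\item $u(\theta)$ is an integer in $[0,\lambda Q^2]$, and it determines $\theta$.
\item $|U_i(\theta)-\tau_i\,u(\theta)|\lesssim1$ for every $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\lambda^j$ divides $I_j$, Lemma~\ref{lem:vdc} shows that a $\theta$-walk makes exactly
\[
J_{c,j}=I_jN_j(\theta_c)/\lambda^j=\lambda^{2(m-j)}N_j(\theta_c)
\]
jumps of coordinate $c$ and level $j$. So coordinate $c$ of $D(\theta)$ is $\sum_j\lambda^{2m-j}N_j(\theta_c)$. Each term is a multiple of $Q$ and is at most $Q^2$, which proves the first item.

Next, $\theta_c[j]=N_j(\theta_c)-\lambda N_{j-1}(\theta_c)$, where $N_0(\theta_c)=0$. Comparing the coefficients of $N_j(\theta_c)$ on both sides, we obtain
\[
u(\theta)=\sum_{c,j}\kappa_{c,j}\lambda^{2(m-j)}N_j(\theta_c)=\lambda\sum_{j=1}^m\lambda^{2(m-j)}\big(\theta_1[j]+\lambda\,\theta_2[j]\big).
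\]
Thus the digits of $u(\theta)/\lambda$ are the digits of $\theta_1$ and $\theta_2$, interleaved. This proves the second item.

For the third, fix $c$ and $j$. The switches $(c,j,h)$ among the first $i$ steps are those with $h<X$, for an integer $X$ with $|X-\tau_iI_j|\le1$. By Lemma~\ref{lem:vdc}, the walk jumps at a number of them that is within $j\lambda+1$ of $\tau_iJ_{c,j}$. As $\kappa_{c,j}\le\lambda^2$, the total error is at most $2m\lambda^2(m\lambda+1)\lesssim1$.
\end{proof}

The next lemma shows that $\theta$-walks are shortest, and that their displacement is optimal by a large margin. Define
\[
g(\theta)=\frac AQ\Big(\theta_1+\frac12,\ \theta_2+\frac12\Big).
\]

\begin{lemma}\label{lem:tilt}
For every class $\theta$ there is a number $C(\theta)$ with the following property. If $Z$ is a walk in $K$ from position $y$ in layer $0$ to position $y'$ in layer $L$, then
\[
\ell(Z)-g(\theta)\cdot(y'-y)\ \ge\ C(\theta),
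\]
with equality if and only if $Z$ is a $\theta$-walk. If $y'\ne y+D(\theta)$, then the left side is at least $C(\theta)+A/\lambda$.
\end{lemma}
\begin{proof}
Define the {\em cost} of traversing an edge to be its length, minus the inner product of $g(\theta)$ with the change in position. The left side of the inequality is the total cost of $Z$. An edge of a slide costs 1 in either direction.

Consider the switch $(c,j,h)$. Let $k=\rev_j(h)+1$ and $x=(\theta_c+\frac12)/\lambda^{m-j}$, so that $0<x<\lambda^j$. In the forward direction, a stay edge costs $2A\lambda^j$ and a jump edge costs $2A\lambda^j+A(k-x)$. In the backward direction each edge costs at least its length. So every traversal in this step costs at least $A\lambda^j$.

The integer part of $x$ is $N_j(\theta_c)$. Its fractional part is $1/2$ if $j=m$. If $j<m$, its fractional part lies in $[1/\lambda,1-1/\lambda]$, because $\theta_c[j+1]\notin\{0,\lambda-1\}$. Hence the two forward costs differ by at least $A/\lambda$, and the jump is the cheaper one exactly when $\rev_j(h)<N_j(\theta_c)$. That is, $\theta$-walks take the cheaper option.

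Let $b_i$ be the smallest forward cost in step $i$, and let $C(\theta)=\sum_ib_i$. The walk $Z$ crosses every step forward at least once, and all costs are positive. This gives the inequality and the case of equality. If $y'\ne y+D(\theta)$, then at some switch $i$ the walk does something other than a single forward traversal of the cheaper option. It then pays at least $b_i+A/\lambda$ in that step.
\end{proof}

We now use the energy to single out one $\theta$-walk between given endpoints.

\begin{lemma}\label{lem:line}
Let $\theta$ be a class, $y\in\Z^2$ and $a,b\in[Q^3]$. Among the $\theta$-walks from $(0,y,a)$ to $(L,y+D(\theta),b)$ there is a unique one of minimum energy, denoted $\pi(\theta,y,a,b)$. Moreover,
\begin{enumerate}
\item its height $z_i$ in layer $i$ satisfies $|z_i|\lesssim Q^4/q_i$, and
\item the paths of two different quadruples $(\theta,y,a,b)$ have no slide edge in common.
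\end{enumerate}
\end{lemma}
\begin{proof}
Let $v=b-a+Mu(\theta)$. In any $\theta$-walk with these endpoints, the height changes $\Delta_i$ at the slides sum to $v$. The numbers $f_i-f_{i-1}$ at the slides sum to 1. Therefore, summing over the slides, the energy of the walk is
\[
\sum_i\frac{\Delta_i^2}{f_i-f_{i-1}}=v^2+\sum_i\frac{\big(\Delta_i-v(f_i-f_{i-1})\big)^2}{f_i-f_{i-1}}.
\]
This is at least $v^2$, with equality exactly when the heights of the walk are
\begin{equation}\label{eq:height}
z_i=a+vf_i-MU_i(\theta).
\end{equation}
These heights belong to $\frac1{q_i}\Z$, since $a$, $v$ and $MU_i(\theta)$ are integers. So this walk exists in $K$, and it is the unique minimizer.

To bound the heights, rewrite \eqref{eq:height} as
\[
z_i=a+(b-a)f_i+Mu(\theta)(f_i-\tau_i)+M\big(\tau_iu(\theta)-U_i(\theta)\big).
\]
By \eqref{eq:time} and Lemma~\ref{lem:shift}, we get $|z_i|\lesssim Q^3+Q^3\cdot Q^2/(q_iQ)+Q^3\lesssim Q^4/q_i$, where the last step uses $q_i\le Q$.

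Finally, a slide edge of the path determines $v=\Delta_i/(f_i-f_{i-1})$. Since $|b-a|<M/2$, it determines $u(\theta)$, and hence $\theta$. Given $\theta$, the position of the edge determines $y$. Its height then determines $a$ by \eqref{eq:height}, and $v$ determines $b$.
\end{proof}

\section{Terminals that select their paths}\label{sec:term}

\paragraph{Construction.}
We build a finite graph $G_0$ in three parts: a core, trees, and terminals.

\medskip\noindent{\em The core.}
A {\em route} is a tuple $\omega=(\theta,y,\mu,\xi,\xi')$, where
\[
\theta\in\Theta^2,\qquad y\in[Q^2]^2\ \text{ with }\ y\bmod Q\in\Theta^2,\qquad \mu\in[Q]^2,\qquad \xi,\xi'\in[Q^2].
\]
The set $\Omega$ of routes has size $|\Theta|^4Q^8\ge Q^{12}/16$. Whenever a route is fixed, we write
\[
\eta=y\bmod Q,\qquad y'=y+D(\theta),\qquad a=Q^2\mu_1+\xi,\qquad b=Q^2\mu_2+\xi',
\]
and $\pi_\omega=\pi(\theta,y,a,b)$. Different routes give different quadruples $(\theta,y,a,b)$. By Lemma~\ref{lem:shift} we have $y'\bmod Q=\eta$.

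The {\em core} is the union of the paths $\pi_\omega$. Their endpoints are called {\em gates}. Gates in layer 0 are on the {\em source side}, and gates in layer $L$ are on the {\em sink side}. The {\em address} of a gate is its position on the source side, and minus its position on the sink side. Every address $x$ has $\|x\|_\infty\le(m+1)Q^2$.

\medskip\noindent{\em The trees.}
Let $\Psi:\R\to\R$ be the piecewise linear function that interpolates the values $\Psi(Qk)=Ak^2/2$ for $k\in\Z$. It is nonnegative and convex, and its slope on $[Qk,Q(k+1)]$ is $\frac AQ(k+\frac12)$. For $x\in\R^2$ let $\Psi(x)=\Psi(x_1)+\Psi(x_2)$.

Every gate is the root of a tree of its own. Let $x$ be the address of the gate, and let $\rho=x\bmod Q$. For $0\le j\le m$, the nodes of depth $j$ are the pairs $p\in[\lambda^j]^2$, and the parent of $p$ is $\floor{p/\lambda}$. In particular, the leaves are indexed by $[Q]^2$. Give the root the value 0, and give a node $p$ of depth $j\ge1$ the value $\floor{\Psi(Q\lambda^{m-j}p+\rho)}$. The edge from a node of depth $j$ to its parent has length
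\[
R_j+(\text{value of the node})-(\text{value of its parent}),\qquad\text{where } R_j=AQ\lambda^{m-j+4}.
\]
The slope of $\Psi$ on $[0,Q^2]$ is at most $A$, so the two values differ by at most $3AQ\lambda^{m-j+1}\le R_j/2$. Thus this length is an integer in $[R_j/2,2R_j]$. With $R=\sum_jR_j$, the path from the leaf $\theta$ to the root has length $R+\floor{\Psi(Q\theta+\rho)}$.

\medskip\noindent{\em The terminals.}
Every route $\omega$ has a {\em source} and a {\em sink}, labeled
\[
s_\omega=\big(\floor{y/Q}-\theta,\ \phi(\eta)+\phi(\mu),\ \xi\big),\qquad
t_\omega=\big(\floor{-y'/Q}-\theta,\ \phi(\eta)-\phi(\mu),\ \xi'\big).
\]
Sources with the same label are the same vertex, and likewise for sinks. A source is never identified with a sink. Sources and sinks are the {\em terminals}. The first entry $\alpha$ of any label satisfies $\|\alpha\|_\infty\le(m+2)Q\le\lambda Q/2$.

Join $s_\omega$ to the leaf $\theta$ in the tree of the gate $(0,y,a)$. Join $t_\omega$ to the leaf $\theta$ in the tree of the gate $(L,y',b)$. These edges are called {\em ports}, and both have length $A+10\|\phi(\mu)\|^2$, where $\|\cdot\|$ is the Euclidean norm. A port that arises from several routes is added only once; Lemma~\ref{lem:port} below shows that these routes have the same $\mu$. This completes the definition of $G_0$.

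Let $P_\omega$ be the path that goes from $s_\omega$ through its port and up the tree to $(0,y,a)$, follows $\pi_\omega$, and then goes down the tree of $(L,y',b)$ and through the port to $t_\omega$.

\paragraph{Analysis.}
Let $r=(\alpha,\nu,\xi)$ be a terminal, and let $\gamma$ be any gate on its side, with position $y$ and address $x$. Define
\begin{equation}\label{eq:psi}
\psi_r(\gamma)=\floor{\Psi(x-Q\alpha)}+10\,\|\phi(y\bmod Q)-\nu\|^2 .
\end{equation}
We call the second summand the {\em digit term}. It lies between 0 and $10\cdot2m\cdot(2\lambda)^2\le2\lambda^4$. If $r$ has a port into the tree of $\gamma$, then the port ends at the leaf $\theta=\floor{x/Q}-\alpha$, and $Q\theta+\rho=x-Q\alpha$. So the path from $r$ to $\gamma$ through this port and this tree has length
\begin{equation}\label{eq:access}
A+R+\psi_r(\gamma).
\end{equation}

\begin{lemma}\label{lem:port}
A source and the position of the gate that one of its ports leads to determine the entries $\theta,y,\mu,\xi$ of every route using that port. For a sink they determine $\theta,y,\mu,\xi'$. Consequently, each terminal has at most one port leading to gates of a given position, and each port lies on exactly $Q^2$ of the paths $P_\omega$.
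\end{lemma}
\begin{proof}
For a source $(\alpha,\nu,\xi)$ and a position $y$, we have $\theta=\floor{y/Q}-\alpha$ and $\phi(\mu)=\nu-\phi(y\bmod Q)$. For a sink $(\beta,\nu',\xi')$ and a position $y'$, we have $\theta=\floor{-y'/Q}-\beta$, $y=y'-D(\theta)$ and $\phi(\mu)=\phi(y'\bmod Q)-\nu'$. In each case these entries determine the gate and the leaf. The remaining entry of the route is arbitrary in $[Q^2]$.
\end{proof}

A terminal has ports at positions that are far apart, so it could serve as a shortcut for other terminals. The next lemma shows that the trees make this unprofitable.

\begin{lemma}\label{lem:far}
Let $r\ne\tilde r$ be terminals on the same side, and let $\gamma$ be any gate on that side. Every path in $G_0$ from $r$ to $\tilde r$ has length at least $A+\psi_r(\gamma)-\psi_{\tilde r}(\gamma)$.
\end{lemma}
\begin{proof}
The claimed bounds telescope, so we may assume that no internal vertex of the path is a terminal on this side. Let $\alpha,\tilde\alpha$ be the first entries of the two labels, and let $x$ be the address of $\gamma$. Both $x-Q\alpha$ and $x-Q\tilde\alpha$ lie in $[-\lambda Q^2,\lambda Q^2]^2$. On $[-\lambda Q^2,\lambda Q^2]$ the slope of $\Psi$ is at most $\lambda A$ in absolute value. Therefore
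\[
\psi_r(\gamma)-\psi_{\tilde r}(\gamma)\le2\lambda AQ\|\alpha-\tilde\alpha\|_\infty+1+2\lambda^4\le2\lambda AQ\|\alpha-\tilde\alpha\|_\infty+A .
\]
The path starts and ends with ports, whose total length is at least $2A$. It remains to show that the part between them has length at least $2\lambda AQ\|\alpha-\tilde\alpha\|_\infty$. We may assume that $\alpha\ne\tilde\alpha$.

Suppose that this part stays within one tree. Then it joins two leaves $\theta,\tilde\theta$ with $\theta-\tilde\theta=\tilde\alpha-\alpha$. Let $j$ be the smallest depth at which their ancestors differ, so that $\|\alpha-\tilde\alpha\|_\infty<\lambda^{m-j+1}$. The path contains two edges between depths $j-1$ and $j$. Their total length is at least $R_j=\lambda^3AQ\cdot\lambda^{m-j+1}$, which is enough.

Otherwise, the path leaves its first tree through the root, and enters its last tree through the root. It then contains two edges between depths 0 and 1, of total length at least $R_1=\lambda^3AQ^2$. This is enough as well, since $\|\alpha-\tilde\alpha\|_\infty\le\lambda Q$.
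\end{proof}

Next we show that the source and the sink of a route select the two positions of the route.

\begin{lemma}\label{lem:select}
Fix a route $\omega$, let $s=s_\omega$ and $t=t_\omega$, and let
\[
\Lambda=\psi_s\big((0,y,a)\big)+\ell(\pi_\omega)+\psi_t\big((L,y',b)\big).
\]
Let $Z$ be a walk in the core from a source-side gate $\gamma$ to a sink-side gate $\gamma'$, whose positions are $\tilde y$ and $\tilde y'$. If $(\tilde y,\tilde y')\ne(y,y')$, then
\[
\psi_s(\gamma)+\ell(Z)+\psi_t(\gamma')\ge\Lambda+18 .
\]
\end{lemma}
\begin{proof}
It suffices to prove a gap of 20 when the floors in \eqref{eq:psi} are removed. Let $\alpha,\beta$ be the first entries of the labels of $s,t$, and let $g=g(\theta)$. Without the floors, the left side is $X_1+X_2+X_3+X_4$, where
\[
X_1=\Psi(\tilde y-Q\alpha)-g\cdot\tilde y,\qquad
X_2=\Psi(-\tilde y'-Q\beta)+g\cdot\tilde y',\qquad
X_3=\ell(Z)-g\cdot(\tilde y'-\tilde y),
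\]
and $X_4\ge0$ is the sum of the two digit terms. Let $X_1^*,\dots,X_4^*$ be the same quantities for $Z=\pi_\omega$. Note that $X_4^*=20\|\phi(\mu)\|^2\le4\lambda^4$.

The convex function $x\mapsto\Psi(x)-g\cdot x$ attains its minimum on the whole square $Q\theta+[0,Q]^2$. At a point of $\ell_1$-distance $\delta$ from this square, it exceeds the minimum by at least $A\delta/Q$. By the definition of the labels, both $y-Q\alpha$ and $-y'-Q\beta$ lie in the square. Hence $X_1\ge X_1^*$ and $X_2\ge X_2^*$. Lemma~\ref{lem:tilt} gives $X_3\ge X_3^*$.

If $\floor{\tilde y/Q}\ne\floor{y/Q}$, then $\tilde y-Q\alpha$ is at distance at least $Q/\lambda$ from the square, because $\tilde y\bmod Q\in\Theta^2$. In this case $X_1\ge X_1^*+A/\lambda$. If $\tilde y'\ne\tilde y+D(\theta)$, then $X_3\ge X_3^*+A/\lambda$ by Lemma~\ref{lem:tilt}. In either case the total gap is at least $\lambda^5-4\lambda^4\ge20$.

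In the remaining case $\floor{\tilde y/Q}=\floor{y/Q}$ and $\tilde y'=\tilde y+D(\theta)$. Then $\tilde y$ and $\tilde y'$ have the same residue $\tilde\eta$ modulo $Q$, and $\tilde\eta\ne\eta$ since $(\tilde y,\tilde y')\ne(y,y')$. By the parallelogram law,
\begin{align*}
X_4&=10\|\phi(\tilde\eta)-\phi(\eta)-\phi(\mu)\|^2+10\|\phi(\tilde\eta)-\phi(\eta)+\phi(\mu)\|^2\\
&=X_4^*+20\|\phi(\tilde\eta)-\phi(\eta)\|^2\ \ge\ X_4^*+20 .\qedhere
\end{align*}
\end{proof}

We can now prove the main property of $G_0$.

\begin{lemma}\label{lem:robust}
Let $\omega$ be a route, and let $P\ne P_\omega$ be a path in $G_0$ from $s_\omega$ to $t_\omega$.
\begin{enumerate}
\item If $\ell(P)<\ell(P_\omega)+18$, then $P$ has the same first edge and the same last edge as $P_\omega$.
\item Either $\ell(P)>\ell(P_\omega)$, or $\ell(P)=\ell(P_\omega)$ and $\En(P)>\En(P_\omega)$.
\end{enumerate}
\end{lemma}
\begin{proof}
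Let $s,t,\Lambda$ be as in Lemma~\ref{lem:select}. By \eqref{eq:access}, $\ell(P_\omega)=2(A+R)+\Lambda$. Both items are clear if $\ell(P)\ge\ell(P_\omega)+18$, so assume otherwise.

Let $s^*$ be the last source on $P$, and let $t^*$ be the first sink after it. Between them $P$ visits no terminal. Each tree meets the core only at its root, and $P$ is simple. So this part of $P$ takes a port and goes up to a source-side gate $\gamma$, follows a path $Z$ in the core to a sink-side gate $\gamma'$, and goes down to a port of $t^*$. By \eqref{eq:access}, its length is
\[
2(A+R)+\psi_{s^*}(\gamma)+\ell(Z)+\psi_{t^*}(\gamma').
\]
If $s^*\ne s$, then by Lemma~\ref{lem:far} the part of $P$ before $s^*$ has length at least $A+\psi_s(\gamma)-\psi_{s^*}(\gamma)$. The analogous bound holds for the part after $t^*$ if $t^*\ne t$. Therefore
\begin{equation}\label{eq:total}
\ell(P)\ge2(A+R)+\psi_s(\gamma)+\ell(Z)+\psi_t(\gamma'),
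\end{equation}
and we may add $A$ to the right side unless $s^*=s$ and $t^*=t$.

By Lemma~\ref{lem:select} and our assumption, the positions of $\gamma$ and $\gamma'$ are $y$ and $y'$. The values $\psi_s(\gamma)$ and $\psi_t(\gamma')$ depend only on these positions, and $\ell(Z)\ge\ell(\pi_\omega)$ by Lemma~\ref{lem:tilt}. So the right side of \eqref{eq:total} is at least $\ell(P_\omega)$. As $A\ge18$, it follows that $s^*=s$ and $t^*=t$. By Lemma~\ref{lem:port}, the path $P$ now uses the same two ports as $P_\omega$, which proves the first item.

In particular, $P$ differs from $P_\omega$ only in that $Z$ replaces $\pi_\omega$, and these two paths have the same endpoints. By Lemma~\ref{lem:tilt}, either $Z$ is longer than $\pi_\omega$, or it is a $\theta$-walk of the same length. In the latter case it has larger energy, by Lemma~\ref{lem:line}.
\end{proof}

It remains to bound the size of $G_0$. Let $G_1$ be the graph obtained from $G_0$ by subdividing every edge of length $k$ into $k$ edges. Slide edges have length 1, so they are not subdivided.

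\begin{lemma}\label{lem:size}
The graph $G_1$ has $\lesssim Q^{10}$ vertices, of which $\lesssim Q^6$ are terminals.
\end{lemma}
\begin{proof}
Positions only increase along a path $\pi_\omega$, so all the positions in the core lie in $[0,(m+1)Q^2]^2$. There are $\lesssim Q^4$ of them. The heights in layer $i$ are multiples of $1/q_i$, so by Lemma~\ref{lem:line} there are $\lesssim Q^4$ of them as well. Thus each layer of the core has $\lesssim Q^8$ vertices, and all the layers together have $\lesssim Q^{10}$.

In a switch of level $j$, each vertex has at most two forward edges, each of length at most $3A\lambda^j$. Subdividing the edges of all the switches therefore adds $\lesssim Q^8\sum_jI_j\lambda^j\lesssim Q^{10}$ vertices.

The height of a gate is in $[Q^3]$, so there are $\lesssim Q^7$ gates. The total length of one tree is at most
\[
\sum_{j=1}^m\lambda^{2j}\cdot2R_j=2AQ\lambda^4\sum_{j=1}^m\lambda^{m+j}\lesssim Q^3 .
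\]
So the subdivided trees have $\lesssim Q^{10}$ vertices. By Lemma~\ref{lem:port} there are $2|\Omega|/Q^2\le2Q^{10}$ ports, and each has length at most $2A$.

Finally, consider the label of a terminal. Its first entry has $\lesssim Q^2$ possible values. Its second entry has $2m$ integer coordinates in $(-\lambda,2\lambda)$, which gives at most $9^mQ^2\lesssim Q^2$ values. Its third entry has $Q^2$ values.
\end{proof}

\section{An $n^{7/5-o(1)}$ lower bound for $+4W$ spanners}\label{sec:lower}

\paragraph{Construction.}
Fix $0<\varepsilon\le1/2$, and let $W=1+\varepsilon$. Choose $\delta>0$ such that $\delta\cdot\En(\pi_\omega)\le\varepsilon$ for every route $\omega$. We assign weights $w$ to the edges of $G_1$. A slide edge $e$ gets weight $1+\delta\cdot\En(e)$, an edge incident on a terminal gets weight $W$, and every other edge gets weight 1. Each slide edge lies on some $\pi_\omega$, so all the weights are in $[1,W]$. No two terminals are adjacent.

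The final graph $G$ is obtained from $G_1$ by replacing every terminal with $Q^4$ {\em copies}. Each copy is joined to all the neighbors of the terminal, by edges of weight $W$. Thus $W_{\max}=W$, and by Lemma~\ref{lem:size} the graph $G$ has $\lesssim Q^{10}$ vertices.

\paragraph{Analysis.}
We identify paths between terminals in $G_0$ with their subdivisions in $G_1$.

\begin{lemma}\label{lem:weighted}
For every route $\omega$, the path $P_\omega$ is the unique path of minimum weight from $s_\omega$ to $t_\omega$ in $G_1$. Every path between them of weight at most $w(P_\omega)+4W$ has the same first and last edges as $P_\omega$.
\end{lemma}
\begin{proof}
Every path $P$ from $s_\omega$ to $t_\omega$ satisfies $w(P)\ge\ell(P)+\delta\En(P)+2\varepsilon$. Equality holds for $P_\omega$, and in particular $w(P_\omega)\le\ell(P_\omega)+3\varepsilon$. Lengths are integers and $\varepsilon<1$, so the first claim follows from the second item of Lemma~\ref{lem:robust}. If $w(P)\le w(P_\omega)+4W$, then $\ell(P)\le\ell(P_\omega)+4+5\varepsilon$, and the first item of that lemma applies.
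\end{proof}

For a route $\omega$, a copy $\hat s$ of $s_\omega$ and a copy $\hat t$ of $t_\omega$, let $P_\omega(\hat s,\hat t)$ be the path in $G$ that follows $P_\omega$ from $\hat s$ to $\hat t$.

\begin{lemma}\label{lem:three}
Let $H$ be a subgraph of $G$ that misses the first edge of $P_\omega(\hat s,\hat t)$, its last edge, and at least one of its slide edges. Then $d_H(\hat s,\hat t)>d_G(\hat s,\hat t)+4W$.
\end{lemma}
\begin{proof}
We have $d_G(\hat s,\hat t)\le w(P_\omega)$. Suppose that $H$ contains a path $\hat Z$ from $\hat s$ to $\hat t$ of weight at most $w(P_\omega)+4W$. Replacing every copy by its terminal turns $\hat Z$ into a walk of the same weight in $G_1$, from $s=s_\omega$ to $t=t_\omega$. Cut this walk at its last visit to $s$, and at the first visit to $t$ after that. We obtain a closed walk $Z_1$ at $s$, a walk $Z_2$ from $s$ to $t$, and a closed walk $Z_3$ at $t$.

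The walk $Z_2$ visits $s$ and $t$ only at its ends, so erasing its loops does not change its first or last edge. By Lemma~\ref{lem:weighted}, these are the first and last edges of $P_\omega$. If $Z_1$ had no edges, then $\hat Z$ would start with the first edge of $P_\omega(\hat s,\hat t)$, which is not in $H$. So $Z_1$ leaves $s$ and returns to it, and $w(Z_1)\ge2W$. In the same way $w(Z_3)\ge2W$.

It follows that $w(Z_2)\le w(P_\omega)$, and so $Z_2=P_\omega$ by Lemma~\ref{lem:weighted}. Slide edges are not incident on terminals, so $\hat Z$ contains all the slide edges of $P_\omega$. One of them is not in $H$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for every $\varepsilon>0$ and every $n\ge C$, there is an undirected graph on $n$ vertices with weights in $[1,1+\varepsilon]$, in which every $+4W_{\max}$ spanner, and hence every $+4W$ spanner, has at least
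\[
n^{7/5}\big/\,2^{C\sqrt{\log n}}
\]
edges.
\end{theorem}
\begin{proof}
We may assume that $\varepsilon\le1/2$. Let $H$ be a $+4W_{\max}$ spanner of $G$. Choose a route $\omega$, a copy $\hat s$ of $s_\omega$, a copy $\hat t$ of $t_\omega$ and a slide edge $e_2$ of $P_\omega$, each uniformly at random. Let $e_1$ and $e_3$ be the first and last edges of $P_\omega(\hat s,\hat t)$.

Recall that $|\Omega|\ge Q^{12}/16$. By Lemma~\ref{lem:port}, a fixed edge of $G$ equals $e_1$ with probability at most
\[
\frac{Q^2}{|\Omega|}\cdot\frac1{Q^4}=O(Q^{-14}),
\]
and the same holds for $e_3$. Every $P_\omega$ has $\Omega(Q^2)$ slide edges by Lemma~\ref{lem:farey}, and different routes share none by Lemma~\ref{lem:line}. So a fixed edge also equals $e_2$ with probability $O(Q^{-14})$. By Lemma~\ref{lem:three}, the spanner always contains one of $e_1,e_2,e_3$. The union bound gives
\[
1\le\sum_{i=1}^3\Pr[e_i\in E(H)]\le|E(H)|\cdot O(Q^{-14}),
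\]
so $|E(H)|=\Omega(Q^{14})=\Omega(2^{14m^2})$.

The graph $G$ has at most $\lambda^{c_0}Q^{10}=2^{10m^2+c_0m}$ vertices, for an absolute constant $c_0$. Given a large $n$, take the largest $m$ for which this number is at most $n$, and add isolated vertices to $G$ so that it has exactly $n$ vertices. Then $m\le\sqrt{\log n}$, and the maximality of $m$ gives $n\le2^{10m^2+O(m)}$. We conclude that
\[
|E(H)|\ge n^{7/5}\big/\,2^{O(m)}\ge n^{7/5}\big/\,2^{O(\sqrt{\log n})}.\qedhere
\]
\end{proof}

\end{document}
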